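\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\pl}{\partial}
\DeclareMathOperator{\osc}{osc}

\title{Return to rest of an oscillating and rotating body\\
in a medium of chaotically moving particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A convex rigid body moves in a collisionless gas in $\R^d$, which is initially Maxwellian. The body may translate and rotate, freely or in a potential field. The particles are reflected according to Maxwell's law, and all repeated collisions are taken into account. We prove that for arbitrary initial data a motion exists for all time, and that in every such motion the body comes to rest. Its velocity is $O(t^{-d-2})$ for specular reflection (rotations that preserve the body being excluded) and $O(t^{-d-1})$ otherwise. For diffuse reflection the leading term of the asymptotics is found. In particular, a linear pendulum of any mass and stiffness, released from a small displacement $X_0$, makes only finitely many oscillations, after which its displacement is asymptotic to a positive multiple of $X_0^3\,t^{-d-1}$. In the oscillatory regime this power law was previously known from numerical experiments.
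\end{abstract}

\section{Introduction}

The rare medium of Newton's \emph{Principia} consists of particles that are at rest and do not interact. Plakhov and Torres \cite{PT} allowed the particles to move chaotically and found the convex bodies of revolution of least resistance. Their calculation uses the fact that a convex body in uniform translation meets each particle at most once. The pressure on an element of the surface is then an explicit integral over a half-space of velocities.

If the motion is not uniform, the body can meet particles that it has already reflected, and the resistance depends on the whole past. Caprino, Marchioro and Pulvirenti \cite{CMP} discovered that this memory destroys exponential relaxation. They showed that a specularly reflecting disk, pulled along its axis by a constant force and started close to its limiting velocity, approaches this velocity like $t^{-d-2}$. For diffuse reflection the law is $t^{-d-1}$ \cite{ACMP}. Other shapes, other reflection laws and the influence of a wall were studied in \cite{Cav,SR,CS,K}; see also the book \cite{BCM} and the recent account in \cite{CDL}.

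Much less is known for a body held by a spring. The decay $t^{-d-2}$ has been proved for specular reflection, a small initial displacement and non-oscillatory motion; see \cite{CMP,CCM}. The proofs rely on the body moving monotonically until it is very close to equilibrium. Tsuji and Aoki \cite{TA} studied the oscillatory case numerically, for diffuse reflection, and observed that the oscillations give way to a decay proportional to $t^{-d-1}$. To our knowledge this has not been proved, nor is there a theorem on the long-time behavior of a rotating convex body in this model.

Here both questions are treated, without restrictions on the mass, the stiffness or the initial data. The body is convex, and its positions form an arbitrary closed connected group of Euclidean motions. This covers a body on a spring, a physical pendulum and a freely tumbling body. The results are as follows.

A motion exists for all time, and each motion converges to an equilibrium. The velocity is $O(t^{-d-2})$ if the reflection is specular and $O(t^{-d-1})$ if it is partly or completely diffuse (Theorem \ref{t1}). For diffuse reflection the deviation from equilibrium, multiplied by $t^{d+1}$, has a limit, which is expressed through the region swept by the body (Theorem \ref{t2}). For a cylinder on a spring, released from a small displacement, this limit is calculated to leading order. It is nonzero for every mass and stiffness (Theorem \ref{t3}), which proves the law of Tsuji and Aoki for small amplitudes.

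We do not prove uniqueness of the motion; for a disk with diffuse reflection, see \cite{IS}. Nor do we claim a lower bound for all data. The exponent $d+1$ is attained by Theorem \ref{t3}, and the exponent $d+2$ by \cite{CCM}.

As in \cite{PT}, we calculate the pressure on each surface element by integrating over velocities. Whatever the body does, convexity ensures that particles with a large normal speed hit it only once, so for them the calculation remains exact. Our main estimate resembles Lemma 3 of \cite{PT}: one adds to a functional a term whose integral is known, so that the integrand can be estimated pointwise. Here the functional is the work done by the body, and the estimate is expressed by the flux of relative entropy. It turns out that the fast particles alone carry away enough entropy to stop the body, so nothing need be known about the slow ones. The use of relative entropy is classical in kinetic theory, and the boundary inequality that we need is due to Darroz\`es and Guiraud \cite{DG}. The division of repeated collisions into recent and old ones comes from \cite{CMP}.

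Section 2 contains the formulas for pressure and resistance, the statement of the problem, and two lemmas on the gas around a body in prescribed motion. In section 3 the work and the memory are estimated. The general problem is solved in section 4, and section 5 is devoted to the linear pendulum. The lemmas of section 2 are proved in the appendix.

\section{Calculation of pressure and resistance}

{\bf 2.1} \ Let $\B\subset\R^d$, $d\ge1$, be a compact convex set such that $\{|y|\le R_0\}\subset\B\subset\{|y|\le R_1\}$, $R_0>0$. Denote by $dS$ the area on $\pl\B$ (the counting measure if $d=1$). Almost every point of $\pl\B$ is regular, that is, has a unique outer unit normal.

Let $\G$ be a closed connected group of motions of $\R^d$, with Lie algebra $\g$. A \emph{motion} of the body is a $C^1$ curve $q(t)\in\G$. At time $t$ the body occupies $q(t)\B$, and its velocity is $\xi=q^{-1}\dot q\in\g$. For $\eta\in\g$ put
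$$
W_\eta(t,y)=\frac{d}{d\tau}\Big|_{\tau=0}q(t)e^{\tau\eta}y,\qquad
\|\eta\|=\max_{y\in\B}|W_\eta(t,y)|.
$$
This norm does not depend on $t$. Let $n=n(t,y)$ be the outer unit normal to $q(t)\B$ at $q(t)y$. Then $W=W_{\xi(t)}$ is the velocity of the surface and $a=W\cdot n$ is its normal component. Since motions preserve volume,
\begin{equation}\label{null}
\int_{\pl\B}W_\eta\cdot n\,dS=0.
\end{equation}

{\bf 2.2} \ At $t=0$ the gas fills the exterior of the body, with distribution density
$$
\rho(v)=(2\pi)^{-d/2}e^{-|v|^2/2}.
$$
A \emph{state} is a triple $z=(t,y,v)$, where $y\in\pl\B$ is regular and $v\in\R^d$. Put $w=v-W$ and $w_n=w\cdot n$. The state is \emph{incoming} if $w_n<0$ and \emph{outgoing} if $w_n>0$. States are counted with the flux measure $d\nu=|w_n|\,dv\,dS\,dt$.

An incoming state is \emph{fresh} if $q(t)y-(t-s)v\notin q(s)\B$ for all $0\le s<t$. Otherwise there is a last time $t_1<t$ at which the particle belonged to the body, at a point $q(t_1)y_1$. For fixed $(t,y)$ we have
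\begin{equation}\label{jac}
v=\frac{q(t)y-q(t_1)y_1}{t-t_1},\qquad
dv=\frac{|(v-W(t_1,y_1))\cdot n(t_1,y_1)|}{(t-t_1)^d}\,dS(y_1)\,dt_1 .
\end{equation}
By the area formula, for almost all $v$ the point $y_1$ is regular, $t_1>0$, and the state $(t_1,y_1,v)$ is outgoing. After substituting \eqref{jac}, the measure $d\nu$ becomes symmetric in the two ends of the flight. Hence the injective map $(t,y,v)\mapsto(t_1,y_1,v)$ preserves $\nu$.

Let $f(t,y,v)\ge0$ be the density of the gas at the surface. Free transport means that on incoming states
\begin{equation}\label{transport}
f(t,y,v)=\begin{cases}\rho(v)&\text{if the state is fresh},\\ f(t_1,y_1,v)&\text{otherwise}.\end{cases}
\end{equation}
Fix $\al\in[0,1]$ and put $v^*=v-2w_nn$. Maxwell's law of reflection, for a surface at the temperature of the gas, says that on outgoing states
\begin{equation}\label{maxwell}
f(t,y,v)=(1-\al)f(t,y,v^*)+\al\,j(t,y)\rho(w),\qquad
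j=\sqrt{2\pi}\int_{w_n<0}|w_n|f\,dv .
\end{equation}
The reflection is specular for $\al=0$ and diffuse for $\al=1$. In all cases $\int w_nf\,dv=0$. Relations involving $f$ are understood almost everywhere, and so are suprema and limits.

\medskip
{\bf 2.3} \ The momentum given to the gas per unit area and unit time is
\begin{equation}\label{P}
P=\int w\,w_nf\,dv=\int_{w_n<0}|w_n|\,\psi(w)f\,dv,
\end{equation}
where
$$
\psi(w)=2(1-\al)|w_n|\,n+\al\big(\sqrt{\pi/2}\;n-w\big).
$$
The resistance $F(t)\in\g^*$, which comprises force and torque, is defined by
$$
\langle F,\eta\rangle=\int_{\pl\B}W_\eta\cdot P\,dS .
$$

Replace $f$ by $\rho$ on all incoming states, and denote the resulting values of $j$, $P$, $F$ by $j_0$, $P_0$, $F_0(\xi)$. For $\al=0$ and a translation, $P_0$ is the pressure of \cite{PT}, up to sign. The difference $F_1=F-F_0(\xi)$ will be called the \emph{memory}. Expanding $\rho(w+W)$ in $W$ gives
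\begin{equation}\label{j0}
j_0=1+\sqrt{\pi/2}\;a+O(a^2)
\end{equation}
and
$$
P_0=n+\frac1{\sqrt{2\pi}}\Big[\Big(4-2\al+\frac{\pi\al}2\Big)a\,n+\al W^\top\Big]+O(|W|^2),
$$
where $W^\top=W-an$. By \eqref{null}, $F_0(\xi)=\Gamma\xi+O(\|\xi\|^2)$, where $\Gamma$ is the classical symmetric friction tensor (cf.\ \cite{MHS}):
\begin{equation}\label{Gamma}
\langle\Gamma\eta,\eta\rangle=\frac1{\sqrt{2\pi}}\int_{\pl\B}\Big[\Big(4-2\al+\frac{\pi\al}2\Big)(W_\eta\cdot n)^2+\al|W_\eta^\top|^2\Big]dS .
\end{equation}

{\bf 2.4} \ The body obeys the Newton--Euler equation
\begin{equation}\label{NE}
I\dot\xi=N(\xi)-dU(q)-F .
\end{equation}
Here $I$ is the inertia tensor, symmetric and positive definite. The gyroscopic term $N$ is quadratic and satisfies $\langle N(\xi),\xi\rangle=0$. The function $U$ is the potential, and $\langle dU(q),\eta\rangle=\frac d{d\tau}\big|_{\tau=0}U(qe^{\tau\eta})$.

A \emph{solution} is a pair $(q,f)$ satisfying \eqref{transport}, \eqref{maxwell} and \eqref{NE}, such that on each compact time interval $\xi$ is Lipschitz and $f\le Ce^{-|v|^2/4}$. Two conditions are imposed throughout.

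\begin{quote}
{\bf A} \ The form \eqref{Gamma} is positive definite.
\end{quote}
\begin{quote}
{\bf B} \ Either $U\equiv0$, or $U\in C^3(\G)$ has compact sublevel sets and only nondegenerate critical points.
\end{quote}

Condition A always holds if $\al>0$. If $\al=0$, it excludes only rotations that slide the surface along itself, which a specularly reflected gas cannot damp.

\begin{example}
If $\G$ consists of the translations $Xe_1$ and $U=\kappa X^2/2$, we obtain the linear pendulum. If $\G$ consists of the rotations about a fixed axis and $U=-\kappa\cos\varphi$, we obtain the physical pendulum. If $\G$ is the group of all proper motions and $U\equiv0$, we obtain the free rigid body.
\end{example}

{\bf 2.5} \ Consider now a prescribed motion on $[0,T]$ with $\|\xi\|\le\Lambda$. Until the end of subsection 3.2, the positive constants $C$, $c$, $\delta_0$ depend on $\Lambda$, $\B$, $\G$ and $\al$, but not on $T$ or on the motion, unless otherwise stated.

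Trace an incoming state $z^0=(t,y,v^0)$ backwards, reflecting it specularly at every collision. This gives a \emph{chain} of incoming states $z^k=(t_k,y_k,v^k)$, where $v^k=(v^{k-1})^*$. The chain ends when a fresh state is reached. Each map $z^0\mapsto z^k$ is injective and preserves $\nu$.

\begin{lemma}\label{l1}
Let a particle move with constant velocity $v$ and belong to the body at times $s<t$. If its state at time $t$ is incoming, or its state at time $s$ is outgoing, then for this state

(a) $|w_n|\le2\max_{[s,t]}\|\xi\|$;

(b) $|w_n|\le C\,(t-s+\osc_{[s,t]}\xi)(1+|v|)$, provided that $t-s\le1$.

\noindent Moreover,

(c) the speeds in any chain differ from each other by at most $C$, and almost every chain is finite.
\end{lemma}

Let $z^m$ be the last state of the chain, and put $\beta_k=\al(1-\al)^{k-1}$, so that $\sum\beta_k\le1$. Iterating \eqref{transport} and \eqref{maxwell}, we get
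\begin{equation}\label{chain}
f(z^0)=(1-\al)^m\rho(v^m)+\sum_{k=1}^m\beta_k\,j(t_k,y_k)\,\rho\big(v^{k-1}-W(t_k,y_k)\big).
\end{equation}
By Lemma \ref{l1}(c), it follows that on incoming states
\begin{equation}\label{fbound}
f(t,y,v)\le Ce^{-|v|^2/3}\Big(1+\sum_{k=1}^m\beta_k\,j(t_k,y_k)\Big).
\end{equation}

\begin{lemma}\label{l2}
(a) For each motion on $[0,T]$, the equations \eqref{transport}, \eqref{maxwell} have a unique solution $f\ge0$ for which $e^{|v|^2/4}f$ is bounded.

(b) If $t-s+\osc_{[s,t]}\xi\le\delta_0$, then $\sup_{[0,t]}j\le C(1+\sup_{[0,s]}j)$.

(c) For a fixed $q(0)$, the map $\xi\mapsto F$ is continuous from $C([0,T])$ to $L^1(0,T)$.
\end{lemma}

\section{Auxiliary estimates}

{\bf 3.1} \ The main lemma says that the gas takes a definite amount of energy from the body, however the body moves. Denote
$$
G(T)=\al\int_0^T\!\!\int_{\pl\B}(j-2)_+\,dS\,dt .
$$

\begin{lemma}\label{l3}
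For any motion with $\|\xi\|\le\Lambda$ on $[0,T]$,
$$
\int_0^T\langle F,\xi\rangle\,dt\ \ge\ c\int_0^T\|\xi\|^2dt+c\,G(T).
$$
\end{lemma}

\begin{proof}
Put
$$
\Phi=f\ln\frac f{\rho(v)}-f+\rho(v)\ge0 .
$$
Fix $(t,y)$. We have
$$
\ln\frac{\rho(w)}{\rho(v)}=W\cdot w+\frac{|W|^2}2,\qquad \int w_nf\,dv=0,\qquad \int w_n\rho(v)\,dv=-a .
$$
Therefore
\begin{equation}\label{point}
\int\Phi\,w_n\,dv=W\cdot P-a+\int f\ln\frac f{\rho(w)}\;w_n\,dv .
\end{equation}

The last integral is non-positive \cite{DG}. Indeed, consider the probability measure $\sqrt{2\pi}\,|w_n|\rho(w)\,dw$ on either half-space. The mean of the incoming values of $f/\rho(w)$ is $j$. By \eqref{maxwell}, each outgoing value is a convex combination of $j$ and of the mirror incoming value. It remains to apply Jensen's inequality to the function $h\ln h$.

Integrating \eqref{point} over $y$ and $t$ and using \eqref{null}, we obtain
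$$
\int_0^T\langle F,\xi\rangle\,dt\ \ge\ \int_{\rm outgoing}\Phi\,d\nu-\int_{\rm incoming}\Phi\,d\nu .
$$
On fresh states $\Phi=0$. Any other incoming state has the same value of $\Phi$ as the outgoing state from which it comes, and this correspondence preserves $\nu$. Thus the right hand side is at least the integral of $\Phi$ over any set of outgoing states that do not return to the body before time $T$.

We choose the states with $w\in\mathcal K=\{w_n>2\Lambda,\ |w|<2\Lambda+1\}$. By Lemma \ref{l1}(a), they do not return, and their mirror states are fresh. Hence on $\mathcal K$ the density is explicit:
$$
h:=\frac f{\rho(v)}=(1-\al)e^{2aw_n}+\al\,j\,e^{W\cdot w+|W|^2/2}.
$$
Since $h\ln h-h+1\ge(\sqrt h-1)^2$, we get
$$
\int_0^T\langle F,\xi\rangle\,dt\ge c\int_0^T\!\!\int_{\pl\B}D\,dS\,dt,\qquad
D=\int_{\mathcal K}(\sqrt h-1)^2dw .
$$

If $\al=0$, then $\sqrt h=e^{aw_n}$ and $D\ge ca^2$.

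Let $\al>0$. By rotational invariance we may fix $n$ and regard $D$ as a continuous function of $(W,j)$ on the set $|W|\le\Lambda$, $j\ge0$. Suppose that $D=0$, that is, $h\equiv1$ on $\mathcal K$. Then $j>0$, because $(1-\al)e^{2aw_n}$ is not identically $1$. Both summands of $h$ are convex in $w$, so both are affine. This gives $W=0$, and then $j=1$. At the point $(0,1)$, the linear part of $h-1$ is
$$
(2-\al)\,aw_n+\al\,W^\top\!\cdot w+\al(j-1),
$$
and it depends injectively on $(W,j-1)$. Hence $D\ge c(|W|^2+(j-1)^2)$ near this point. Finally, $D\ge cj$ for large $j$. By compactness, $D\ge c\,(|W|^2+(j-2)_+)$ everywhere.

In both cases, integration over $\pl\B$ and condition A complete the proof.
\end{proof}

{\bf 3.2} \ A body that oscillates with large amplitude compresses the gas, so a uniform bound for the resistance is not immediate. The following weaker statement is sufficient.

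\begin{lemma}\label{l4}
Under the assumptions of Lemma \ref{l3}, $|F(t)|\le C+b(t)$, where $b\ge0$ and $\int_0^Tb\,dt\le C\,G(T)$.
\end{lemma}

\begin{proof}
Substitute \eqref{fbound} in \eqref{P} and use $j\le2+(j-2)_+$. The estimate holds with
$$
b(t)=C\int_{\pl\B}\int_{w_n<0}|w_n|\,e^{-|v|^2/4}\sum_{k=1}^m\beta_k\,\big(j(t_k,y_k)-2\big)_+\,dv\,dS .
$$
If $\al=0$, then $b=0$. Otherwise, integrate in $t$ and make the measure-preserving substitution $z^0\mapsto z^k$ in the $k$th term. By Lemma \ref{l1}(c), $e^{-|v|^2/4}\le Ce^{-|v^k|^2/5}$. Hence this term is at most $C\beta_kG(T)$, and it remains to sum over $k$.
\end{proof}

{\bf 3.3} \ From now on, constants may depend on the motion under consideration. Put
\begin{equation}\label{p}
p=d+2\ \text{ if }\ \al=0,\qquad p=d+1\ \text{ if }\ \al>0 .
\end{equation}

\begin{lemma}\label{l5}
Let a motion on $[0,\infty)$ satisfy $\|\xi(t)\|\le\ve(t)$, where $\ve$ is non-increasing and tends to zero. Denote
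$$
\bar\ve(t)=\frac1t\Big(1+\int_0^t\ve(s)\,ds\Big).
$$
Then $j$ is bounded, and for $t\ge1$
$$
|F_1(t)|\le C\ve(t/2)^2+C\bar\ve(t)^p,\qquad
|j-j_0|\le C\ve(t/2)^2+C\bar\ve(t)^{d+1}.
$$
The states with $t_1\ge t/2$ contribute only to the first terms of these bounds.
\end{lemma}

\begin{proof}
Let $t>T$. By Lemma \ref{l1}(a), the states with $t_1\ge T$ lie in the layer $|w_n|\le2\ve(T)$. For the other states, \eqref{fbound} involves only the values of $j$ on $[0,T]$. Therefore
$$
j(t,y)\le C\big(1+\sup_{[0,T]}j\big)+C\ve(T)^2\sup_{[0,t]}j,
$$
where $C$ does not depend on $T$. Taking $T$ large, we see that $j$ is bounded. Thus $|f-\rho|\le Ce^{-|v|^2/3}$ on all incoming states.

Only states that are not fresh contribute to $F_1$ and $j-j_0$. Those with $t_1\ge t/2$ lie in the layer $|w_n|\le2\ve(t/2)$ and contribute $O(\ve(t/2)^2)$. If $t_1<t/2$, then by \eqref{jac}
$$
|v|\le\frac2t\Big(2R_1+\int_0^t\ve\Big)\le C\bar\ve(t).
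$$
Since $\ve\le\bar\ve$, also $|w|\le C\bar\ve(t)$. These velocities fill a volume $O(\bar\ve^{\,d})$, and for them $|w_n|\le C\bar\ve$ and $|w_n||\psi(w)|\le C\bar\ve^{\,p-d}$.
\end{proof}

\section{Solution of the problem}

\subsection{Convergence to equilibrium}

\begin{theorem}\label{t1}
Let conditions A and B hold, and let $p$ be given by \eqref{p}. For any $q(0)$ and $\xi(0)$ there exists a solution on $[0,\infty)$. For every such solution, $q(t)$ converges to a critical point $q_*$ of $U$, and
$$
\|\xi(t)\|=O(t^{-p}),\qquad t\to\infty .
$$
If $U\not\equiv0$, then also $q(t)=q_*e^{\theta(t)}$ for large $t$, with $\|\theta(t)\|=O(t^{-p})$.
\end{theorem}

\begin{proof}
\emph{A priori estimates.} For any solution, \eqref{NE} gives
$$
\Big[\tfrac12\langle I\xi,\xi\rangle+U(q)\Big]_0^T=-\int_0^T\langle F,\xi\rangle\,dt .
$$
By Lemma \ref{l3}, the right hand side is non-positive. Hence $\|\xi\|$ and $|dU(q)|$ are bounded by a constant $\Lambda$ that depends only on the initial energy. Applying Lemma \ref{l3} again, with this $\Lambda$, we find
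\begin{equation}\label{apriori}
\int_0^T\|\xi\|^2dt+G(T)\le C
\end{equation}
uniformly in $T$. By Lemma \ref{l4} and \eqref{NE}, $\|\dot\xi\|$ is bounded by the sum of a constant and an integrable function. So $\xi$ is uniformly continuous on the whole interval of existence.

\emph{Existence.} Suppose that a solution is given on $[0,t_0]$, $t_0\ge0$. Consider continuations of $\xi$ to $[t_0,t_0+\tau]$, where $\tau\le\delta_0/2$, with oscillation at most $\delta_0/2$. Here $\delta_0\le1$ is taken from Lemma \ref{l2}(b) for the bound $\Lambda+1$. By that lemma, the value of $\|\dot\xi\|$ prescribed by the right hand side of \eqref{NE} is bounded by a number $L_0$ that does not depend on the continuation or on $\tau$.

Take $\tau$ so small that also $L_0\tau\le\delta_0/2$. Then integration of \eqref{NE} maps the compact convex set of $L_0$-Lipschitz continuations into itself. The map is continuous by Lemma \ref{l2}(c), and Schauder's theorem provides a continuation of the solution.

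If a maximal solution were defined only on $[0,T_*)$ with $T_*<\infty$, then $\xi$ would have a limit at $T_*$. By Lemma \ref{l2}, $j$ and $F$ would be bounded up to $T_*$, and the solution could be continued. Hence $T_*=\infty$.

\emph{Convergence.} Uniform continuity and \eqref{apriori} imply that $\xi(t)\to0$. By Lemma \ref{l5}, $F(t)\to0$. Integrating \eqref{NE} over $[t,t+1]$, we conclude that $dU(q(t))\to0$. If $U\not\equiv0$, the curve $q(t)$ stays in a compact set that contains finitely many critical points, so it converges to one of them, $q_*$.

\emph{Rate.} If $U\equiv0$, put $\zeta=\xi$. Otherwise put $\zeta=(\theta,\xi)$, where $q=q_*e^\theta$, and let $H$ be the Hessian of $U$ at $q_*$. For $t$ larger than some $t_0$,
\begin{equation}\label{lin}
\dot\zeta=L\zeta+g,\qquad |g|\le C|\zeta|^2+C|F_1| .
\end{equation}
The linear part is $I\dot\xi=-\Gamma\xi$ in the first case, and $\dot\theta=\xi$, $I\dot\xi=-H\theta-\Gamma\xi$ in the second.

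The operator $L$ has no eigenvalues on the imaginary axis. In the first case this is clear. In the second, let $(H-\omega^2I+i\omega\Gamma)\theta=0$ with $\omega$ real and $\theta\ne0$. Pairing with $\bar\theta$ and taking the imaginary part gives $\omega=0$, which contradicts the nondegeneracy of $H$. As $\zeta$ is bounded, it follows that
\begin{equation}\label{green}
\zeta(t)=O(e^{-ct})+\int_{t_0}^\infty\mathsf G(t-s)g(s)\,ds,
\end{equation}
where the Green function satisfies $|\mathsf G(\tau)|\le Ce^{-c|\tau|}$ and $\int_\R\mathsf G=-L^{-1}$.

Choose the norm so that $\|\xi\|\le|\zeta|$. Put $\ve(t)=\sup_{s\ge t}|\zeta(s)|$ for $t\ge t_0$, and let $\ve$ be a large constant on $[0,t_0)$. The function $\bar\ve$ of Lemma \ref{l5} is non-increasing and tends to zero. Moreover,
$$
\bar\ve(t)\ge1/t,\qquad \bar\ve(t/2)\le2\bar\ve(t),\qquad \ve(t/4)\le4\bar\ve(t).
$$
Splitting the integral in \eqref{green} at $s=t/2$ and using Lemma \ref{l5}, we obtain for large $t$
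\begin{equation}\label{boot}
\ve(t)\le C\ve(t/4)^2+C\bar\ve(t)^p .
\end{equation}

Since $p\ge2$, the function $Y=t\bar\ve$ satisfies $Y'=\ve\le C(Y/t)^2$. But $Y/t\to0$, so eventually $Y'\le Y/(4t)$, and $Y=O(t^{1/4})$. Then $Y'=O(t^{-3/2})$, so $Y$ is bounded. Thus $\bar\ve=O(t^{-1})$ and $\ve=O(t^{-2})$. By \eqref{boot}, a bound $\ve=O(t^{-k})$ implies $\ve=O(t^{-\min\{2k,p\}})$. After finitely many steps we get $\ve=O(t^{-p})$.

In particular $\xi$ is integrable, so $q(t)$ also has a limit when $U\equiv0$.
\end{proof}

\subsection{The leading term for diffuse reflection}

Let $\al=1$. The leading term is produced by the particles that the body leaves behind with almost zero velocity. Denote by $n_*$ and $W_\eta^*$ the values of $n$ and $W_\eta$ in the position $q_*$, and put
$$
K_\eta(x)=\int_{\pl\B}\big((x-q_*y)\cdot n_*\big)_+\;W^*_\eta\cdot n_*\,dS(y).
$$
Let $\E$ be the set of pairs $(s,y)\in\R_+\times\pl\B$ such that $q(s)y\notin q(\tau)\B$ for all $\tau>s$. Define $\mathcal C\in\g^*$ by
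\begin{equation}\label{C}
\langle\mathcal C,\eta\rangle=\sqrt{\frac\pi2}\int_\E|a|\,\big[\,j\rho(W)-\rho(0)\big]\,K_\eta\big(q(s)y\big)\,dS\,ds,
\end{equation}
where $a$, $j$ and $W$ are evaluated at $(s,y)$.

\begin{theorem}\label{t2}
Let $\al=1$. For every solution on $[0,\infty)$, the integral \eqref{C} converges and $t^{d+1}F_1(t)\to\mathcal C$. If $U\equiv0$, then
$$
t^{d+1}\xi(t)\to-\Gamma^{-1}\mathcal C .
$$
Otherwise
$$
t^{d+1}\theta(t)\to-H^{-1}\mathcal C,\qquad t^{d+1}\xi(t)\to0 .
$$
\end{theorem}

\begin{proof}
By Theorem \ref{t1}, Lemma \ref{l5} applies with $\ve(t)=C(1+t)^{-d-1}$. Together with \eqref{j0}, it gives $|j(s,y)-1|\le C(1+s)^{-d-1}$. It also shows that the states with $t_1\ge t/2$ contribute $O(t^{-2d-2})$ to $F_1$.

For the other states we use \eqref{jac}, writing $(s,y')$ for $(t_1,y_1)$ and marking with a prime the quantities evaluated there. Their contribution to $\langle F_1(t),\eta\rangle$ is
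$$
\int_{\pl\B}\int_0^{t/2}\!\!\int_{\pl\B}\chi_t\,\frac{|w_n|\,w_n'}{(t-s)^d}\;W_\eta\cdot\psi(w)\,\big[j'\rho(w')-\rho(v)\big]\,dS(y')\,ds\,dS(y).
$$
Here $\chi_t=1$ if the flight from $x'=q(s)y'$ to $q(t)y$ starts in an outgoing state, ends in an incoming state, and does not meet the body in between. Otherwise $\chi_t=0$.

We have $|v|+|w|\le C/t$, and the expression in square brackets is $O((1+s)^{-d-1})$. So the integrand, multiplied by $t^{d+1}$, has the integrable majorant $C(1+s)^{-d-1}$. As $t\to\infty$,
$$
v\to0,\qquad w'\to-W',\qquad \psi(w)\to\sqrt{\pi/2}\;n_*,\qquad
-t\,w_n\to\sigma:=(x'-q_*y)\cdot n_* .
$$
If $\sigma\le0$ or $a'\ge0$, the rescaled integrand tends to zero. Let $\sigma>0$ and $a'<0$. We show that, almost everywhere, $\chi_t$ tends to the indicator of $\E$.

If $x'$ is interior to $q(\tau)\B$ for some $\tau>s$, then $\chi_t=0$ for large $t$.

Suppose that $x'$ belongs to the body at some time $\tau>s$, but is never interior to it after time $s$. Then $x'=q(\tau)y''$, where either $y''$ is not regular or $a(\tau,y'')=0$. The map $(\tau,y)\mapsto q(\tau)y$ is locally Lipschitz, with Jacobian $|a|$. By the area formula, such points $x'$ form a null set, and the pairs $(s,y')$ with $a'\ne0$ that are mapped into this set also form a null set.

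Finally, let $(s,y')\in\E$ and let $t$ be large. By Lemma \ref{l1}(b), the flight does not meet the body during some interval $(s,s+\delta]$, where $\delta$ does not depend on $t$. For any fixed $T$ it does not meet the body during $[s+\delta,T]$ either, since $v\to0$. At a time $\tau\in[T,t)$, the height of the particle above the supporting hyperplane of $q(t)\B$ at $q(t)y$ is at least $\sigma(t-\tau)/(2t)$. The height of any point of $q(\tau)\B$ is at most
$$
\int_\tau^t\ve\le C(\tau^{-d}-t^{-d})\le C\,T^{-d}\,\frac{t-\tau}t .
$$
Choosing $T$ large, we conclude that $\chi_t=1$ for large $t$.

Dominated convergence now gives $t^{d+1}F_1\to\mathcal C$. The quadratic terms in \eqref{lin} are $O(t^{-2d-2})$, so $t^{d+1}g$ tends to the vector $g_\infty$ whose $\xi$-component is $-I^{-1}\mathcal C$ and whose $\theta$-component, if present, is zero. By \eqref{green}, $t^{d+1}\zeta\to-L^{-1}g_\infty$, as claimed.
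\end{proof}

\section{The linear pendulum: exact asymptotics}

Let $\B=[-\ell,\ell]\times\Omega$ be a cylinder with a convex base $\Omega$, and let $\al=1$. The cylinder may be arbitrarily thin. It has mass $M$ and moves along its axis, its displacement $X(t)$ being subject to the potential $\kappa X^2/2$. By \eqref{Gamma}, the friction coefficient is
$$
\gamma=\frac{(4+\pi)|\Omega|+S_{\rm lat}}{\sqrt{2\pi}},
$$
where $S_{\rm lat}$ is the lateral area. (For $d=1$, put $|\Omega|=1$ and $S_{\rm lat}=0$.)

By Theorem \ref{t2}, the limit $X_\infty=\lim t^{d+1}X(t)$ exists for all initial data. We calculate it for small amplitudes. Let $u$ be the solution of
$$
M\ddot u+\gamma\dot u+\kappa u=0,\qquad u(0)=1,\quad \dot u(0)=0 .
$$
If $\gamma^2\ge4M\kappa$, then $u$ decreases to zero, and we put
$$
\mathcal I=\int_0^\infty\dot u^2u\,ds .
$$
If $\gamma^2<4M\kappa$, then $u(s+\pi/\omega)=-\vartheta u(s)$, where
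$$
\omega=\frac{\sqrt{4M\kappa-\gamma^2}}{2M},\qquad \vartheta=e^{-\pi\gamma/(2M\omega)} .
$$
In this case define $s_1\in(0,\pi/\omega)$ by $u(s_1)=\vartheta^2$, and put
$$
\mathcal I=\frac1{1+\vartheta^3}\int_0^{s_1}\dot u^2u\,ds .
$$
In both cases $\mathcal I>0$.

\begin{theorem}\label{t3}
Let $M,\kappa>0$ be arbitrary, $X(0)=X_0$ and $\dot X(0)=0$. Then, uniformly over all solutions,
$$
X_\infty=\frac{\pi\,|\Omega|^2\,\mathcal I}{2\,(2\pi)^{d/2}\,\kappa}\;X_0^3+o(X_0^3),\qquad X_0\to0 .
$$
In particular, for small $X_0\ne0$ the pendulum eventually stays on the side from which it was released, and $X(t)\sim X_\infty t^{-d-1}$.
\end{theorem}

\begin{proof}
By symmetry we may assume that $X_0>0$. In this proof the constants do not depend on $X_0$ or on the solution.

The energy does not exceed its initial value, so $|X|+|\dot X|\le CX_0$. By Lemma \ref{l1}(a), all incoming states that are not fresh lie in a layer $|w_n|\le CX_0$. By \eqref{fbound}, $\sup j\le C+CX_0^2\sup j$, so $j\le C$ for small $X_0$. Consequently,
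\begin{equation}\label{small}
|F-\gamma\dot X|\le CX_0^2,\qquad \big|j-1-\sqrt{\pi/2}\;a\big|\le CX_0^2
\end{equation}
for all times. The equation for $u$ is exponentially stable. Hence $X/X_0\to u$ and $\dot X/X_0\to\dot u$, uniformly on $[0,\infty)$.

The lateral surface does not contribute to \eqref{C}, since $a=0$ there. On the front and rear faces, the set $\E$ is determined by the conditions $s\in\E_+(X)$ and $s\in\E_-(X)$, respectively, where
$$
\E_\pm(X)=\{s:\ \pm X(s)>\pm X(\tau)\ \text{ for all }\tau>s\}.
$$
In both cases $a=-|\dot X(s)|$ and, for $\eta=e_1$, $K_\eta=|\Omega|X(s)$. By \eqref{small},
$$
j\rho(W)-\rho(0)=-\sqrt{\pi/2}\;\rho(0)|\dot X|+O(X_0^2).
$$
The function $X$ is strictly monotone on each of the sets $\E_\pm(X)$, so the integral of $|\dot X||X|$ over them is $O(X_0^2)$. Thus
$$
X_\infty=-\frac{\mathcal C}\kappa=\frac{\pi\rho(0)|\Omega|^2}{2\kappa}\,\mathcal J(X)+O(X_0^4),\qquad
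\mathcal J(X)=\int_{\E_+(X)\cup\E_-(X)}\dot X^2X\,ds .
$$

For $x\ne0$ in the range of $X$, let $s_X(x)$ be the last time at which $X=x$. Changing the variable, we get
$$
\mathcal J(X)=\int_{\min\{0,\,\inf X\}}^{\max X}x\,\big|\dot X(s_X(x))\big|\,dx .
$$
Suppose that $x\ne0$ is not a critical value of $u$. If $u$ takes the value $x$, then $s_{X/X_0}(x)\to s_u(x)$. If not, then for small $X_0$ neither does $X/X_0$. By bounded convergence,
$$
X_0^{-3}\mathcal J(X)=\mathcal J(X/X_0)\to\mathcal J(u).
$$

It remains to check that $\mathcal J(u)=\mathcal I$. In the non-oscillatory case $\E_+(u)=[0,\infty)$ and $\E_-(u)=\emptyset$. In the oscillatory case, $\E_+(u)\cup\E_-(u)$ is the union of the intervals $[k\pi/\omega,\ k\pi/\omega+s_1)$, $k=0,1,\dots$. The integral over the $k$th interval is $(-\vartheta)^{3k}$ times the integral over $[0,s_1)$. Summing the geometric series gives $\mathcal I$.
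\end{proof}

\appendix
\section*{Appendix}

\subsection*{Proof of lemma \ref{l1}}

We prove (a) and (b) for the incoming state; the other case follows by reversing time. Let $x(\tau)$ be the position of the particle.

{\bf (a)} \ Put $\lambda=\max_{[s,t]}\|\xi\|$. By convexity, $q(s)\B$ lies in the half-space $(x-x(t))\cdot n\le\lambda(t-s)$. It contains $x(s)=x(t)-(t-s)v$. Hence $v\cdot n\ge-\lambda$, and $0>w_n\ge-2\lambda$.

{\bf (b)} \ In the frame of the body, the particle follows the curve $y(\tau)=q(\tau)^{-1}x(\tau)$. We have $|y(\tau)|\le C$ on $[s,t]$, and
$$
\dot y=Q^{-1}v-\xi y,
$$
where $Q(\tau)$ is the linear part of $q(\tau)$ and $\xi$ is regarded as an affine vector field. Therefore the oscillation of $\dot y$ on $[s,t]$ is at most $C(t-s+\osc\xi)(1+|v|)$.

Let $e$ be the outer normal to $\B$ at $y(t)$. By convexity $(y(t)-y(s))\cdot e\ge0$, so $\dot y\cdot e\ge0$ at some time in $[s,t]$. On the other hand, $\dot y(t)\cdot e=w_n<0$. This proves (b).

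{\bf (c)} \ We use the virial argument, which is standard for exterior billiards. Let $u_0,\dots,u_l$ be successive velocities in a part of a chain, in the order of increasing time. At the $i$th collision, with normal $n_i$ and normal velocity of the surface $a_i$,
$$
u_i-u_{i-1}=c_in_i,\quad c_i>0,\qquad |u_i|^2-|u_{i-1}|^2=2c_ia_i .
$$
Let $o(\tau)=q(\tau)0$ and $A=(x-o)\cdot\dot x$. At the $i$th collision, $A$ increases by at least $R_0c_i$. During a flight with velocity $u_i$ we have $\dot A=(u_i-\dot o)\cdot u_i$, which is non-negative if $|u_i|\ge\Lambda$.

Suppose that $|u_i|\ge\Lambda$ for $0<i<l$. Comparing the values of $A$ just before the first collision and just after the last one, we get $R_0\sum c_i\le R_1(|u_0|+|u_l|)$. Since $\big||u_l|^2-|u_0|^2\big|\le2\Lambda\sum c_i$, it follows that
$$
\big||u_l|-|u_0|\big|\le2\Lambda R_1/R_0 .
$$
In the general case, apply this inequality starting from the last velocity of modulus less than $\Lambda$, if there is one. This gives $|u_l|\le|u_0|+\Lambda+2\Lambda R_1/R_0$. The same argument applies with $u_0$ and $u_l$ interchanged.

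Now let $Z$ be the set of states whose chains are infinite and have all speeds at most $k$. Then $\nu(Z)<\infty$. The map $z^0\mapsto z^1$ sends $Z$ into itself, is injective and preserves $\nu$. Hence $\int_Zt_1\,d\nu=\int_Zt\,d\nu$. But $t_1<t$, so $\nu(Z)=0$. Every infinite chain has bounded speeds, and $k$ is arbitrary. This proves (c). \hfill$\Box$

\subsection*{Proof of lemma \ref{l2}}

{\bf (a)} \ Multiply \eqref{chain} by $\sqrt{2\pi}|w_n|$ and integrate over $v$. We obtain a linear equation
$$
j=\phi_0+\mathsf Kj,
$$
where $0\le\phi_0\le C$ and the operator $\mathsf K$ is positive. Its bounded non-negative solutions correspond, by \eqref{chain} and \eqref{maxwell}, to the required functions $f$.

Let $\omega(\delta)$ be the sum of $\delta$ and the modulus of continuity of $\xi$. By Lemma \ref{l1}(b), the states with $t_1>t-\delta$ satisfy $|w_n|\le C\omega(\delta)(1+|v|)$. Hence
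$$
|\mathsf K\phi(t,y)|\le C\sup_{[0,t-\delta]}|\phi|+C\omega(\delta)\sup_{[0,t]}|\phi| .
$$
In the norm $\sup e^{-\mu t}|\phi|$ this gives $\|\mathsf K\|\le Ce^{-\mu\delta}+C\omega(\delta)$. This is at most $1/2$ if $\delta$ is small and then $\mu$ is large. So there is a unique bounded solution, $j=\sum_k\mathsf K^k\phi_0\ge0$.

{\bf (b)} \ Separating in the same way the states with $t_1>s$, we get
$$
\sup_{[0,t]}j\le C\big(1+\sup_{[0,s]}j\big)+C\delta_0\sup_{[0,t]}j .
$$
It suffices to take $C\delta_0\le1/2$.

{\bf (c)} \ Let $\xi_i\to\xi$ uniformly. These functions have a common modulus of continuity, so the series in (a) converge uniformly in $i$.

For almost every incoming state, the chain for the limit motion is finite and has transversal collisions at regular points. The chain for the $i$th motion converges to it. Indeed, consider the first backward flight. Lemma \ref{l1}(b) excludes a collision during a short initial interval, uniformly for large $i$. After that, the limit flight keeps a positive distance from the body up to time $0$ if the state is fresh, and up to any time larger than $t_1$ otherwise. In the latter case its continuation enters the interior of the body immediately beyond $t_1$. So the collision times and points converge. The normal of a convex body is continuous on the set of regular points, so the reflected velocities converge too. The argument is repeated finitely many times.

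By dominated convergence, the free terms $\phi_0$ converge in $L^1$, and $\mathsf K_i\phi\to\mathsf K\phi$ in $L^1$ for each continuous $\phi$. The substitutions $z^0\mapsto z^k$, used as in Lemma \ref{l4}, show that the operators $\mathsf K_i$ are uniformly bounded in $L^1$. Hence they converge strongly in $L^1$. Each term of the series therefore converges, and $j_i\to j$ in $L^1$.

By \eqref{P} and \eqref{chain}, the resistance is obtained from $j$ by an affine operator of the same kind, with the additional weight $W_\eta\cdot\psi(w)$. The same argument gives $F_i\to F$ in $L^1$. \hfill$\Box$

\end{document}
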